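\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,mathrsfs,mathtools,tikz-cd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fod}{\mathfrak{d}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
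\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\hT}{\widehat{\mathsf{T}}}
\newcommand{\sV}{\mathsf{N}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Quivers and higher genus curves in cluster varieties]{Quivers and higher genus curves in cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that refined Donaldson--Thomas invariants of quivers with potential are generating series of higher genus punctured Gromov--Witten invariants of holomorphic symplectic cluster varieties, in any dimension. This extends a theorem of Arg\"uz and Bousseau to all genera, all potentials and all general stability parameters. The curves are counted with reduced virtual classes. The main step is an all-genus version, for cluster varieties, of the higher dimensional tropical vertex of Arg\"uz and Gross.
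\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
The Donaldson--Thomas (DT) invariants of a quiver with potential count its semistable representations. They jump as the stability parameter varies, and they do so by the rule that governs counts of holomorphic disks in mirror symmetry \cite{KS08,KS14}. Arg\"uz and Bousseau \cite{AB} turned this analogy into an equality. If the attractor invariants are trivial, then the numerical DT invariants are genus zero punctured Gromov--Witten invariants of a holomorphic symplectic cluster variety. The dimension $d$ of this variety is the rank of the skew-symmetrized Euler form.

Numerical DT invariants are Euler characteristics, and they are refined by weight polynomials. For $d=2$, Bousseau \cite{Bou20} showed that this refinement corresponds to curves of higher genus. Whether this persists in higher dimension is asked in the introduction of \cite{AB}. The same question is asked for scattering diagrams in \cite{AG,GS}. There is an immediate obstacle: in genus $g$ the relevant moduli spaces have virtual dimension $(3-d)g$, so for $d\geq4$ their virtual classes vanish unless $g=0$.

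We answer the question for holomorphic symplectic cluster varieties. The symplectic form singles out a trivial part of the obstruction theory on each component of a curve. Removing it gives a reduced virtual class of dimension $g$. We compute the resulting invariants, and show that they recover the refined DT invariants of every quiver with potential.

\subsection{Background and main results}

\subsubsection{Refined DT invariants}
Let $(Q,W)$ be a quiver with potential, $N_Q=\bigoplus_{i\in Q_0}\Z s_i$ its lattice of dimension vectors, and $\omega_Q$ the skew-symmetrized Euler form. We write $\bO_\gamma^{+,\theta}(q)$ for the rational refined DT invariant of a dimension vector $\gamma$ at a stability parameter $\theta\in\gamma^\perp$; see \S\ref{sec_dt}. Its value at $q^{1/2}=1$ is the invariant studied in \cite{AB}. Throughout the paper,
\[
q=e^{\sqrt{-1}\,\hbar},\qquad [k]=\frac{q^{k/2}-q^{-k/2}}{q^{1/2}-q^{-1/2}},\qquad R_\ell=\frac{(-1)^{\ell-1}}{\ell\,[\ell]},
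\]
and $|n|$ denotes the divisibility of an element $n$ of a lattice.

\subsubsection{Higher genus punctured Gromov--Witten invariants}
A symplectic seed $(N,(e_i)_{i\in I},\omega)$ defines a cluster variety. It has log Calabi--Yau compactifications $(X,D)$, which are blow-ups of toric varieties with exceptional divisors $\cE_i$, $i\in I$; see \S\ref{sec_cluster}. Let $\ba\in\Z^I$, and let $x$ be a general point of the hyperplane $(\sum a_ie_i)^\perp$ in $M_\RR=\Hom(N,\RR)$. In \S\ref{sec_reduced} we define a series
\[
\GW_\ba^x=\sum_{\tau}k_\tau\,\varpi_\tau\,N_\tau\,\hbar^{2g(\tau)-1}.
\]
The sum is over the wall types of any genus which pass through $x$ and have intersection numbers $a_i$ with the $\cE_i$. The invariant $N_\tau$ is an integral of $(-1)^g\lambda_g$ over the reduced class. The coefficient $k_\tau$ is that of \cite{GS}, and $\varpi_\tau$ is a monomial in periods of the symplectic form. In genus zero the reduced class is the usual virtual class and $\varpi_\tau=1$.

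\subsubsection{Main results}
Our first result is the all-genus form of the main theorem of \cite{AB}.

\begin{theorem}\label{thm_A}
Let $(Q,W)$ have trivial refined attractor invariants, and let $I\subset Q_0$ contain all $i$ with $s_i\notin\ker\omega_Q$. Let $(X,D)$ be a log Calabi--Yau compactification of the cluster variety of a symplectic seed $(N,(e_i)_{i\in I},\omega)$. Let $\psi\colon N_Q\to N$ be a linear map with $\psi(s_i)=e_i$ and $\psi^*\omega=\omega_Q$. If $\gamma\in\NN^I$ is neither in $\ker\omega_Q$ nor a multiple of an $s_i$, then for every general $x\in\psi(\gamma)^\perp$ and $\theta=\psi^\vee(x)$,
\[
\bO_\gamma^{+,\theta}(q)=\frac{2\sin(\hbar/2)}{|\psi(\gamma)|}\,\GW_\gamma^x .
\]
\end{theorem}

The correspondence of \cite{AB} is the limit $\hbar\to0$; see Remark \ref{rem_genus0}, which also discusses the normalization. Our second result has no hypothesis on the quiver, the potential or the dimension vector, and it reaches every chamber of stability parameters.

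\begin{theorem}\label{thm_B}
Let $(Q,W)$ be any quiver with potential, and let $\gamma_0$ be a dimension vector. There are a log Calabi--Yau compactification $(X,D)$ of a holomorphic symplectic cluster variety of dimension $2|Q_0|$, dimension vectors $(\delta_i)_{i\in I}$, and parameters $(t_i)_{i\in I}$, each a root of unity times a rational power of $q$, with the following property. For every $0<\gamma\leq\gamma_0$ and every $\gamma$-general $\theta$,
\[
\bO_\gamma^{+,\theta}(q)=\frac{2\sin(\hbar/2)}{|\gamma|}\sum_{\substack{\ba\in\NN^I\\ \sum a_i\delta_i=\gamma}}t^\ba\,\GW_\ba^{x},
\]
where $t^\ba=\prod t_i^{a_i}$ and $x=(\theta,\xi)$, with $\xi\in\RR_{<0}^{Q_0}$ very general.

If $Q$ is acyclic, one can take $I=Q_0$, $\delta_i=s_i$ and $t_i=1$, independently of $\gamma_0$.
\end{theorem}

Both results follow from Theorem \ref{thm_vertex}, which computes $\GW_\ba^x$ for every $(X,D)$ and every $\ba\in\Z^I$ from the quantum cluster scattering diagram. Its proof has three steps.
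\begin{itemize}
\item[(i)] Each component of a curve of wall type lies in a two-dimensional stratum. Its reduced class comes from the log Gromov--Witten theory of a finite cover of this stratum.
\item[(ii)] A gluing formula writes each $N_\tau$ as a product of invariants of surfaces.
\item[(iii)] The strata which meet the $\cE_i$ are blow-ups or mutations of toric surfaces. They support curves meeting the $\cE_i$ negatively, which have no counterpart for the quiver. We compute their contributions and show that the excess cancels.
\end{itemize}

We note two limitations. First, the higher genus invariants are defined on a sufficiently fine log modification of $(X,D)$. We prove that $\GW_\ba^x$ does not depend on the modification. Second, the variety in Theorem \ref{thm_B} is built from the attractor invariants of the dimension vectors $\leq\gamma_0$, so the number of blow-ups may grow with $\gamma_0$.

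\subsection{Related works}

\subsubsection*{Dimension two}
Correspondences between quivers and curves in surfaces go back to \cite{GPS,GP,RW}. The higher genus theory is due to Bousseau \cite{Bou19,Bou20,BouQM}, and has been developed further, still for surfaces, in \cite{KSU,BC}. We use Bousseau's results for toric surfaces and for $(-1)$-curves as input. For $d=2$, Theorem \ref{thm_vertex} is his quantum tropical vertex.

\subsubsection*{Genus zero}
The proof in \cite{AB} rests on the theorem of Arg\"uz--Gross \cite{AG}, which uses the consistency of the canonical wall structure \cite{GS}. We use neither result, and work with one wall type at a time. This approach follows the genus zero gluing calculations of \cite{ABtoric} for toric varieties and of \cite{Gr} for K3 surfaces. The comparison of punctured and log maps in Proposition \ref{prop_vertex} is modelled on the one in \cite{Gr}.

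\subsubsection*{Other sources}
Reduced classes for holomorphic symplectic targets originate in \cite{BL}. The tropical description of quantum scattering in \S\ref{sec_flow} is known \cite{FS,Mandel,ABflow}; we include the short argument in the form that we need. The cancellation in step (iii) is a local form of the mutation invariance of scattering diagrams \cite{GHKK,BouQM}. The lattice in Theorem \ref{thm_B} is that of principal coefficients \cite{GHKK}. Encoding initial walls by blow-ups is an idea of \cite{GPS,KS14}.

\section{Refined Donaldson--Thomas invariants of quivers}

\subsection{Refined DT invariants and wall-crossing}\label{sec_dt}
Let $N_Q^+$ be the set of non-zero dimension vectors, and let $M_Q=\Hom(N_Q,\Z)$. If $Q$ has $a_{ij}$ arrows from $i$ to $j$, then $\omega_Q(s_i,s_j)=a_{ij}-a_{ji}$. We put $\kappa(\gamma)=(-1)^{\chi_Q(\gamma,\gamma)}$, where $\chi_Q$ is the Euler form.

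For $\theta\in\gamma^\perp\subset M_{Q,\RR}$, a representation of dimension $\gamma$ is semistable if $\theta\leq0$ on its subrepresentations. The parameter $\theta$ is \emph{$\gamma$-general} if it vanishes only on the elements of $N_Q$ collinear with $\gamma$. For such $\theta$, let $\cM$ be the moduli space of semistable representations, and put
\[
\Omega_\gamma^{+,\theta}(q)=q^{-\dim\cM/2}\sum_{i,j}(-1)^i\dim\mathrm{Gr}_jH^i(\cM,\phi_{\mathrm{Tr}(W)}IC)\,q^{j/2}\in\Z[q^{\pm1/2}].
\]
Here $IC$ is generically the constant sheaf in degree zero, and $\mathrm{Gr}$ refers to the weight filtration. If there is no stable representation, the invariant is zero. The rational invariants are
\begin{equation}\label{eq_rational}
\bO_\gamma^{+,\theta}(q)=\sum_{\gamma=k\gamma'}\frac{\kappa(\gamma')^{k-1}}{k\,[k]}\,\Omega_{\gamma'}^{+,\theta}(q^k).
\end{equation}

Let $\mathfrak g=\prod_{\gamma\in N_Q^+}\CC[\![\hbar]\!]z^\gamma$, with bracket $[z^\gamma,z^{\gamma'}]=[\omega_Q(\gamma,\gamma')]\,z^{\gamma+\gamma'}$. For each $\theta\in M_{Q,\RR}$, an element $\sg\in\exp\mathfrak g$ factors uniquely as $\sg_-^\theta\,\sg_0^\theta\,\sg_+^\theta$, according to the sign of $\theta(\gamma)$.

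\begin{theorem}[Wall-crossing formula \cite{KS08,DM}]\label{thm_wc}
There is $\sg\in\exp\mathfrak g$ such that, for all $\gamma$ and all $\gamma$-general $\theta$, the coefficient of $z^\gamma$ in $\log\sg_0^\theta$ is $\bO_\gamma^{+,\theta}(q)$.
\end{theorem}

This is the consistency of the stability scattering diagram \cite{Br,ABflow}. The usual signs have been absorbed by the substitution $z^\gamma\mapsto-\kappa(\gamma)z^\gamma$. We use the same coefficient to define $\bO_\gamma^{+,\theta}$ for every $\theta\in\gamma^\perp$. It depends only on the signs of $\theta(\delta)$ for $0<\delta\leq\gamma$. If $\theta$ is close to $\theta'$, then in degrees $\leq\gamma$ the element $\sg_0^\theta$ is the middle factor of $\sg_0^{\theta'}$.

Apply this to the attractor point $\theta'=\omega_Q(\gamma,-)$. If $\gamma=\gamma'+\gamma''$ and $\theta'(\gamma')=0$, then $[z^{\gamma'},z^{\gamma''}]=0$. So $\bO_\gamma^{+,\theta}$ is constant for $\theta\in\gamma^\perp$ near $\theta'$. Its value is the \emph{attractor invariant} $\bO_\gamma^{+,\star}$. It is related by \eqref{eq_rational} to Laurent polynomials $\Omega_\gamma^{+,\star}\in\Z[q^{\pm1/2}]$.

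\begin{definition}
We say that $(Q,W)$ has \emph{trivial refined attractor invariants} if, for $\gamma\notin\ker\omega_Q$, the invariant $\bO_\gamma^{+,\star}$ is $R_\ell$ when $\gamma=\ell s_i$ and is zero otherwise.
\end{definition}

For a quiver without loops, this means that $\Omega_\gamma^{+,\star}=0$ unless $\gamma=s_i$ or $\gamma\in\ker\omega_Q$. For an acyclic quiver, the condition holds for all $\gamma$, including those in $\ker\omega_Q$ \cite{Br}.

\subsection{Flow trees}\label{sec_flow}
A \emph{symplectic seed} consists of a lattice $N$ of rank $d$, a non-degenerate integral skew-symmetric form $\omega$, and finitely many elements $e_i\in N$, $i\in I$. We write $M=\Hom(N,\Z)$ and $\nu(n)=\omega(n,-)\in M$. As in \cite{AB}, we always assume that the vectors $v_i=\nu(e_i)$ are primitive. We denote by $\one_i$ the basis of $\Z^I$, and put $p(\ba)=\sum a_ie_i$.

Let $P\subset N$ be a rank two sublattice on which $\omega$ is non-zero. Let $p_1,\dots,p_r\in P$ be non-zero, with non-zero sum. Choose a general line of direction $p_j$ in $P_\RR$ for each $j$. Consider the trivalent rational tropical curves with one leg of weighted direction $p_j$ on each of these lines, and one further leg. We put
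\[
\sT(p_1,\dots,p_r)=\sum_{\text{curves}}\ \prod_{\text{vertices}}\big[\,|\omega(p',p'')|\,\big],
\]
where $p',p''$ are the weighted directions of two edges at the vertex. This does not depend on the lines \cite{FS,Bou19}. We have $\sT(p_1)=1$. If $r\geq2$ and the $p_j$ are collinear, then $\sT=0$.

\begin{lemma}\label{lem_local}
Let $\psi\colon N_Q\to N$ satisfy $\psi^*\omega=\omega_Q$. Let $y\in M_\RR$ be such that $P=y^\perp\cap N$ is as above. For $\psi(\delta)\in P\setminus\{0\}$, let $c_\delta^\pm$ be the value of $\bO_\delta^{+,\theta}$ at $\theta=\psi^\vee(y\pm\epsilon\,\nu\psi(\delta))$, where $0<\epsilon\ll1$. Then
\[
c_\delta^-=\sum_{r\geq1}\frac1{r!}\sum_{\substack{\delta_1+\dots+\delta_r=\delta\\ \psi(\delta_j)\in P\setminus\{0\}}}\sT(\psi\delta_1,\dots,\psi\delta_r)\prod_jc_{\delta_j}^+ .
\]
\end{lemma}

\begin{proof}
The $z^\delta$ with $\psi(\delta)=0$ are central and occur in no bracket, so we discard them. By the factorizations of $\sg_0^{\psi^\vee(y)}$, the $c^+$ and the $c^-$ are the incoming and outgoing rays of a consistent scattering diagram in the plane $y+\nu(P_\RR)$. Hence $c_\delta^-$ is a universal polynomial in the $c^+$.

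By polarization, it suffices to compute the coefficient of $\epsilon_1\cdots\epsilon_r$ for incoming rays $\epsilon_jz^{\delta_j}$ with $\epsilon_j^2=0$. As in \cite{GPS,FS}, move these rays into general position. Consistency is restored by adding a ray $[|\omega_Q(\delta',\delta'')|]\,AB\,z^{\delta'+\delta''}$ whenever two rays $Az^{\delta'}$ and $Bz^{\delta''}$ cross. The rays involving all the $\epsilon_j$ correspond to the curves counted by $\sT$.
\end{proof}

Fix a complete fan $\tS$ in $M_\RR$. We call a codimension two cone $\sigma\in\tS$ a \emph{joint} if $\omega$ is non-zero on $P_\sigma=\sigma^\perp\cap N$. A statement holds for $\tS$ \emph{sufficiently fine} if it holds whenever each member of some finite set of rational hyperplanes is a union of cones. This set may depend on the class under consideration, but not on the point $x$.

For $p\in N\setminus\{0\}$, a point $x\in p^\perp$ is \emph{general} if it lies on no other rational hyperplane. Let $x$ be general, and let $y\in x+\RR\nu(p)$. If $n\in N$ vanishes at $y$ and $\omega(p,n)=0$, then $n$ vanishes at $x$, so $n$ is collinear with $p$. Thus $y^\perp\cap N$ has rank at most two, and $\omega$ is non-zero on it when the rank is two. If $p^\perp$ is a union of cones, the line therefore meets the codimension two skeleton only at interior points $y$ of joints $\sigma$, and there $y^\perp\cap N=P_\sigma$. For $p'\in P_\sigma\setminus\{0\}$, all but countably many points of $y+\RR\nu(p')$ are general in $(p')^\perp$.

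\begin{definition}\label{def_tree}
A \emph{tropical tree} ending at $x$ consists of a tree $G$ oriented towards a leg $L_\out$, classes $\ba_V,\ba_E\in\Z^I$ for its vertices, edges and legs, and a map $h\colon G\to M_\RR$, such that:
\begin{itemize}
\item[(i)] at each vertex $V$, the outgoing class is $\ba_V$ plus the sum of the incoming classes;
\item[(ii)] each vertex $V$ maps to the interior of a joint $\sigma_V$;
\item[(iii)] each edge or leg $E$ has $p_E:=p(\ba_E)\neq0$, has direction $-\nu(p_E)$, and runs in the interior of a codimension one cone $\sigma_E\subset p_E^\perp$;
\item[(iv)] $L_\out$ ends at $x$.
\end{itemize}
Its \emph{class} is that of $L_\out$. It is a \emph{disk} if $L_\out$ is its only leg. It is a \emph{flow tree} if all $\ba_V$ vanish and the other legs are unbounded, with classes of the form $\ell\one_i$, $\ell\geq1$. We allow a flow tree to be a half-line without vertices.
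\end{definition}

Define
\[
F_\ba^x=\sum_h\frac1{|\Aut h|}\prod_V\sT\big((p_E)_{E\to V}\big)\prod_{\text{legs of class }\ell\one_i}R_\ell .
\]
The sum is over the finitely many flow trees of class $\ba$ ending at $x$. The notation $E\to V$ means that $E$ is incoming at $V$, and the last product is over the unbounded legs. Clearly $F_\ba^x=0$ unless $\ba\in\NN^I$. Refining a sufficiently fine fan only inserts bivalent vertices, so it does not change $F_\ba^x$.

\begin{definition}\label{def_compatible}
\emph{Compatibility data} between $(Q,W,\gamma)$ and a symplectic seed consist of a linear map $\psi\colon N_Q\to N$, dimension vectors $\delta_i\in N_Q^+$, and series $t_i\in\CC[\![\hbar]\!]$. We require $\psi^*\omega=\omega_Q$, $\psi(\gamma)\neq0$, $\psi(\delta_i)=e_i$, and
\begin{equation}\label{eq_compatible}
\bO_\delta^{+,\star}=\sum_{i,\ell\,:\,\ell\delta_i=\delta}R_\ell\,t_i^\ell
\end{equation}
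for $\delta=\gamma$ and for all $0<\delta\leq\gamma$ outside $\ker\omega_Q$.
\end{definition}

\begin{proposition}\label{prop_flow}
Given compatibility data, for $\tS$ sufficiently fine and $x\in\psi(\gamma)^\perp$ general,
\[
\bO_\gamma^{+,\psi^\vee(x)}=\sum_{\sum a_i\delta_i=\gamma}t^\ba F_\ba^x .
\]
\end{proposition}

\begin{proof}
Assume that the hyperplanes $\psi(\delta)^\perp$, $0<\delta\leq\gamma$, are unions of cones. We use induction on $\gamma$, and then on the number of joints met by $x+\RR_{\geq0}\nu\psi(\gamma)$. If there are none, the left side is the attractor invariant, because $\psi^\vee\nu\psi(\gamma)=\omega_Q(\gamma,-)$. The formula is then \eqref{eq_compatible}.

Otherwise, apply Lemma \ref{lem_local} at the first joint. The right side satisfies the same recursion, obtained by removing the last vertex of a flow tree. If $r\geq2$ and some $\delta_j$ lies in $\ker\omega_Q$, then all the $\psi(\delta_k)$ are collinear and the term vanishes. The induction hypothesis applies to the remaining terms.
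\end{proof}

This proof uses only Theorem \ref{thm_wc}. It therefore also identifies the $F_\ba^x$ with the coefficients of the quantum cluster scattering diagram, that is, of the consistent diagram whose incoming walls carry the quantum dilogarithms $\exp\sum_\ell R_\ell z^{\ell\one_i}$.

\section{Higher genus punctured Gromov--Witten invariants of cluster varieties}

\subsection{Cluster varieties}\label{sec_cluster}
Let $\Sigma$ be a smooth projective fan in $M_\RR$ containing the rays $\RR_{\geq0}v_i$. Let $X_\Sigma$ be its toric variety, with torus $T$, and let $\overline D_i$ be the divisor of $v_i$. We assume that $e_i$ does not change sign on any cone containing $v_i$. Then $z^{e_i}$ is a morphism $\overline D_i\to\PP^1$, and its fiber $H_i$ over a point $c_i\in\CC^*$ is transverse to the toric strata, as required in \cite{AG}. We also assume that the $H_i$ are disjoint. Both conditions can be achieved for any seed, by refining $\Sigma$ and taking the $c_i$ distinct.

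Let $X$ be the blow-up of $X_\Sigma$ along the $H_i$, and let $D$ be the strict transform of the toric boundary. The pair $(X,D)$ is a \emph{log Calabi--Yau compactification} of the cluster variety $X\setminus D$ \cite{GHK,AB}. We identify its cone complex with $\Sigma$.

A smooth projective refinement $\tS$ of $\Sigma$ defines a log modification $\tX\to X$, with strata $\tX_\sigma$ and Artin fan $\mathcal X=[X_{\tS}/T]$. We still write $\cE_i$ for the pull-back to $\tX$ of the exceptional divisor over $H_i$. Let $\fod_i$ be the union of the cones $\rho\in\Sigma$ with $v_i\in\rho\subset e_i^\perp$. Then $\cE_i$ meets $\tX_\sigma$ if and only if $i$ belongs to
\[
I_\sigma=\{i\in I\mid\sigma\subset\fod_i\}.
\]
For $n\in N$ we have
\begin{equation}\label{eq_div}
\operatorname{div}(z^n)=\sum_m\langle n,m\rangle\tX_{\RR_{\geq0}m}+\sum_i\langle n,v_i\rangle\cE_i ,
\end{equation}
where $m$ runs over the primitive generators of the rays of $\tS$. The divisors on the right generate $\operatorname{Pic}\tX$, and these are all the relations.

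\subsection{Wall types}
Let $\Lambda_\sigma\subset M$ be the lattice of vectors tangent to a cone $\sigma$. A decorated type $\tau$ \cite{ACGS} consists of a graph $G$, cones $\sigma_V,\sigma_E\in\tS$, contact orders $u(V,E)\in\Lambda_{\sigma_E}$ pointing away from $V$, genera $g_V$, and curve classes $\beta_V$ on $\tX$.

\begin{definition}
A realizable decorated type is a \emph{wall type} if $G$ is a tree with one leg $L_\out$, the tropical maps of this type form a cone of dimension $d-2$, and the images of $L_\out$ sweep out a cone of dimension $d-1$. Its genus is $g(\tau)=\sum g_V$.
\end{definition}

This is the definition of \cite{GS}, with the restriction $g_V=0$ removed. The balancing condition imposed there is automatic when the moduli space is non-empty.

Let $\sM(\tau)$ be the moduli space of basic stable punctured maps to $\tX$ marked by $\tau$. It is a proper Deligne--Mumford stack \cite[Theorem A]{ACGS}. Put $\ba_V=(\beta_V\cdot\cE_i)_{i\in I}$. For $\ba\in\Z^I$ with $p(\ba)\neq0$ and for general $x\in p(\ba)^\perp$, let $\mathcal T_\ba^x$ be the set of wall types such that $\sM(\tau)\neq\emptyset$, $\sum_V\ba_V=\ba$, and $x$ lies in the cone swept out by $L_\out$.

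The contact orders at a vertex of a punctured map give the intersection numbers of $\beta_V$ with the boundary divisors \cite[Proposition 2.29]{ACGS}. Moreover, $\ba_V$ is supported on $I_{\sigma_V}$. By \eqref{eq_div}, the tropicalization $h$ of any punctured map to $\tX$ therefore satisfies
\begin{equation}\label{eq_balance}
\sum_Eu(V,E)+\nu(p(\ba_V))=0,\qquad\langle p(\ba_V),h(V)\rangle=0 .
\end{equation}
In particular, the total class of $\tau\in\mathcal T_\ba^x$ is determined by $\ba$ and $x$. Its image in $X$ depends only on $\ba$ and on the cone of $\Sigma$ containing $x$. It is the class $\beta_\ba^x$ of \cite{AB}.

\begin{proposition}\label{prop_types}
Let $\tS$ be sufficiently fine, and let $\tau\in\mathcal T_\ba^x$. There is a unique tropical map of type $\tau$ whose leg passes through $x$, and it is a disk of class $\ba$. Conversely, a disk and a choice of genera $g_V$ determine a wall type.
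\end{proposition}

\begin{proof}
Orient $G$ towards $L_\out$, and define $\ba_E$ by Definition \ref{def_tree}(i). By \eqref{eq_balance} and induction from the leaves, $E$ has weighted direction $u_E=-\nu(p_E)$ and maps into $p_E^\perp$. The edge $E$ splits $\beta_\ba^x$ into two effective classes on $X$. So $\ba_E$ lies in a finite set independent of $\tS$ and $x$, and we may assume that the hyperplanes $p_E^\perp$ are unions of cones.

Let $A$ be the vector space spanned by the cone of tropical maps of type $\tau$. The position of $E$ gives a linear map $\phi_E\colon A\to p_E^\perp/\RR u_E$. By the definition of a wall type, $\phi_{L_\out}$ is an isomorphism. This gives the uniqueness. It also shows that $u_E\neq0$ for all $E$, since otherwise changing the length of $E$ would not move the leg.

Give $M_\RR$ the symplectic form transported from $\omega$ by $\nu$. Then $p_E^\perp/\RR u_E$ is the symplectic reduction of $M_\RR$ along $u_E$. The pull-back of its form by $\phi_E$ equals the pull-back of the form of $M_\RR$ by the position of either vertex of $E$. This form on $A$ is thus independent of $E$, and it is non-degenerate for $E=L_\out$. Hence every $\phi_E$ is an isomorphism. It follows that $\sigma_E$ spans $p_E^\perp$, and that the positions of each vertex $V$ span a symplectic subspace of dimension $d-2$.

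It remains to exclude $\dim\sigma_V=d-1$. In that case all the $p_E$ at $V$ are collinear, and $u_E$ is tangent to $\sigma_V$. We could then slide $V$ along $u_E$ without changing $\phi_{L_\out}$, a contradiction.

Conversely, in a disk the span of $\sigma_V$ projects isomorphically onto $p_E^\perp/\RR u_E$ for each $E$ adjacent to $V$. So its deformations are parametrized by the position of the leg, and its type is a wall type. The classes $\beta_V$ are determined by their intersection numbers with the divisors in \eqref{eq_div}.
\end{proof}

\subsection{Reduced virtual classes}\label{sec_reduced}
Let $\sigma$ be a joint. Put
\[
K=\{n\in N\mid\omega(P_\sigma,n)=0\},\qquad M_\sigma=K^\perp\cap M,\qquad T_\sigma=M_\sigma\otimes\CC^* .
\]
The lattice $M_\sigma$ is the saturation of $\nu(P_\sigma)$, and it meets $\Lambda_\sigma$ trivially. Let $w_\sigma>0$ be the value of $\omega$ on a suitably ordered basis of $P_\sigma$, and put
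\[
\eta_\sigma=[M:\Lambda_\sigma\oplus M_\sigma],\qquad\varpi_\sigma=\eta_\sigma/w_\sigma .
\]
For $p\in P_\sigma$, the image of $\nu(p)$ in $M/\Lambda_\sigma=\Hom(P_\sigma,\Z)$ has divisibility $w_\sigma|p|$. Computing determinants in this lattice gives
\begin{equation}\label{eq_period}
|\omega(p,p')|=\varpi_\sigma\,\big|{\det}_{M_\sigma}(\nu p,\nu p')\big|\qquad(p,p'\in P_\sigma).
\end{equation}
Thus $\varpi_\sigma$ is the period of the holomorphic symplectic form on $T_\sigma$, divided by $(2\pi)^2$.

Let $Y\subset X_{\tS}$ be the open toric subvariety given by the cones containing $\sigma$ and their faces. The stack $\cZ=[Y/T_\sigma]$ is a $\Hom(K,\CC^*)$-torsor over the open substack $[Y/T]\subset\mathcal X$. To lift a log map from $[Y/T]$ to $\cZ$ is to lift the induced homomorphism $K\to\overline\cM^\gp$ to $\cM^\gp$.

If $i\in I_\sigma$, then $e_i\in P_\sigma$, so $\langle n,v_i\rangle=0$ for $n\in K$. By \eqref{eq_div}, the functions $z^n$, $n\in K$, are sections of $\cM_{\tX}^\gp$ on a neighborhood $Z$ of $\tX_\sigma$. They define a strict morphism
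\[
Z\longrightarrow\cZ .
\]
Its differential relative to $\mathcal X$ is the map $T^{\log}_{Z}\to\Hom(K,\mathcal O_Z)$ given by the forms $d\log z^n$. Along $\tX_\sigma$, this map restricts to an isomorphism on the subbundle $\Lambda_\sigma\otimes\mathcal O$. After shrinking $Z$, the morphism is therefore smooth. Its relative tangent bundle $\mathcal F$ has rank two.

Now let $\tau$ be the wall type of a disk, with genera $g_V$. Splitting all the edges gives types $\tau_V$ with one vertex. Let $\sM_V$ be their moduli spaces. Let $\fM(\tau)$ and $\fM_V$ be the corresponding stacks of punctured maps to $\mathcal X$. For a realizable type of genus $g$ with $k$ legs, whose cone of tropical maps has dimension $c$, this stack is reduced of pure dimension $3g-3+k-c$, and the maps of exactly that type are dense \cite[Proposition 3.30 and Remark 3.31]{ACGS}. Let $\fZ_V$ be the stack of objects of $\fM_V$ together with a lift to $\cZ$, where $\sigma=\sigma_V$.

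\begin{lemma}\label{lem_torsor}
The stack $\fZ_V$ is a $\Hom(K,\CC^*)$-torsor over an open substack of $\fM_V$. For an object $C/B$ of $\fZ_V$, the homomorphism $K\to\Gamma(C,\cM_C^\gp)$ factors through $\Gamma(B,\cM_B^\gp)$.
\end{lemma}

\begin{proof}
An element $n\in K$ defines a piecewise linear function on the dual graph of each fiber, and a line bundle on $C$. A lift trivializes these line bundles. If a lift exists, the line bundle has degree zero on each component, so the function is harmonic. Its slopes on the legs vanish, since their contact orders lie in $M_\sigma$. By the maximum principle it is constant.

Conversely, the locus where these functions are constant is open. Over it, the corresponding sections of $\overline\cM_C^\gp$ come from $\overline\cM_B^\gp$, so the line bundles come from $B$. Their trivializations also come from $B$, because $\pi_*\mathcal O_C=\mathcal O_B$.
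\end{proof}

Over $\fZ_V$, the stack $\sM_V$ is open in the space of lifts of the universal map along the smooth morphism $Z\to\cZ$. So $\sM_V\to\fZ_V$ has the perfect obstruction theory $(R\pi_*f^*\mathcal F)^\vee$. Smooth pull-back to $\fZ_V$, followed by virtual pull-back \cite{Man}, is a bivariant class for $\sM_V\to\fM_V$. We denote its value on $[\fM_V]$ by $[\sM_V]^\red$.

By \cite[Theorem C]{ACGS} there is a cartesian square
\begin{equation}\label{eq_split}
\begin{tikzcd}
\sM(\tau)\arrow[r,"\delta"]\arrow[d]&\prod_V\sM_V\arrow[d]\\
\fM^\ev(\tau)\arrow[r,"\delta^\ev"]&\prod_V\fM_V^\ev
\end{tikzcd}
\end{equation}
whose horizontal maps are finite and representable. The superscript $\ev$ means that the evaluations at the split nodes are lifted from $\mathcal X$ to $\tX$.

The morphism $\fM_V^\ev\to\fM_V$ is smooth. So our bivariant class factors uniquely as smooth pull-back followed by a bivariant class $\varepsilon_V^\red$ for $\sM_V\to\fM_V^\ev$, as in \cite[Proposition 17.4.2]{Fu}. Explicitly, one composes it with the Gysin map of the regular embedding $\sM_V\to\sM_V\times_{\fM_V}\fM_V^\ev$.

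\begin{definition}
The \emph{reduced virtual class} is
\[
[\sM(\tau)]^\red=\Big(\prod_V\varepsilon_V^\red\Big)[\fM^\ev(\tau)].
\]
With $g=g(\tau)$, and $\lambda_g$ the top Chern class of the Hodge bundle $\mathbb E$, we put
\begin{gather*}
N_\tau=\frac1{|\Aut\tau|}\int_{[\sM(\tau)]^\red}(-1)^g\lambda_g,\qquad\varpi_\tau=\prod_V\varpi_{\sigma_V}^{2g_V},\\
\GW_\ba^x=\sum_{\tau\in\mathcal T_\ba^x}k_\tau\,\varpi_\tau\,N_\tau\,\hbar^{2g(\tau)-1}.
\end{gather*}
As in \cite{GS}, $k_\tau$ is the index in $\Lambda_{\sigma_{L_\out}}$ of the image of the integral tangent vectors to the universal leg.
\end{definition}

The classes $\beta_V$ are effective and non-zero, and their sum is fixed. So there are finitely many terms in each genus. We show in \S\ref{sec_gluing} that the reduced class has dimension $g$.

\begin{remark}\label{rem_vir}
The usual obstruction theory of $\sM_V\to\fM_V$ is composed of ours and of the theory $(R\pi_*\Hom(K,\mathcal O_C))^\vee$ for $\fZ_V\to\fM_V$. The latter morphism is smooth, with obstruction bundle $(\mathbb E^\vee)^{\oplus(d-2)}$. Since $G$ is a tree, functoriality of virtual pull-back and \cite[Theorem C]{ACGS} give
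\[
[\sM(\tau)]^\vir=\big((-1)^g\lambda_g\big)^{d-2}\cap[\sM(\tau)]^\red .
\]
In particular, the two classes agree if $g=0$ or $d=2$.
\end{remark}

\section{Scattering calculation of the higher genus invariants}

\subsection{Vertices and surfaces}
Let $\sigma$ be a joint. Let $Y'$ be the toric variety with the same fan as $Y$ and with lattice $\Lambda_\sigma\oplus M_\sigma$, and let $\cZ'=[Y'/T_\sigma]$. The stratum $Y'_\sigma$ is a toric surface with torus $T_\sigma$. Its Artin fan $\cS=[Y'_\sigma/T_\sigma]$ is a closed stratum of $\cZ'$. Define
\[
S_\sigma=Z\times_{\cZ}\cS .
\]
This is a log smooth surface, finite of degree $\eta_\sigma$ over $\tX_\sigma$.

We call $\sigma$ \emph{inner} if its interior lies in the interior of a codimension one cone of $\Sigma$ contained in some $\fod_i$. Otherwise we call it \emph{outer}.

\begin{lemma}\label{lem_surfaces}
\begin{itemize}
\item[(i)] If $\sigma$ is outer, then $S_\sigma$ is the blow-up of $Y'_\sigma$ at one point of the divisor of $v_i$ for each $i\in I_\sigma$, and $\cE_i$ cuts out the exceptional curve. If moreover $I_\sigma\neq\emptyset$, then $w_\sigma=\eta_\sigma=1$.
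\item[(ii)] If $\sigma$ is inner, then the $e_i$, $i\in I_\sigma$, are all equal to one vector $e$. The surface $S_\sigma$ is toric with lattice $M_\sigma$, and each $\cE_i$, $i\in I_\sigma$, cuts out a fiber of $z^e$. In this toric structure, a contact order $\nu(p)$ becomes $\nu(p^\sharp)$, where
\[
p^\sharp=p+|I_\sigma|\max(0,\omega(e,p))\,e .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $I_\sigma=\emptyset$, we can take $Z$ open in $Y$, and then $S_\sigma=Y'_\sigma$. Suppose that $i\in I_\sigma$, and let $\rho\subset\fod_i$ be the smallest cone of $\Sigma$ containing $\sigma$. Since $e_i\in P_\sigma$, the vector $v_i$ is not tangent to $\sigma$.

If $\sigma$ is outer, then $\rho$ has codimension two and $\rho+\RR_{\geq0}v_i$ is a smooth cone of $\Sigma$. So $v_i$ is primitive in $M/\Lambda_\sigma$. This forces $w_\sigma=1$, and hence $\eta_\sigma=1$. The center $H_i$ meets the toric surface of $\rho$ transversally at one point, and $\tX_\sigma\to X_\rho$ is a log modification. This proves (i).

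If $\sigma$ is inner, then $\rho$ spans $e_i^\perp$ and contains $v_i$, which determines $e_i=e$. Put $f=\prod_{i\in I_\sigma}(z^e-c_i)$, and consider the mutated characters $z^nf^{-\langle n,\nu(e)\rangle}$, as in \cite{GHK}. On the maximal cone containing $\rho$ where $e\geq0$, the strict transform of $\overline D_i=\{x_1=0\}$ lies in the chart of the blow-up obtained by replacing the coordinate $x_1$ by $x_1/f$. On the other maximal cone, the same holds with $z^{-|I_\sigma|e}f$ in place of $f$.

So the mutated characters make a neighborhood of $X_\rho$ toric. Its fan is the image of the original fan under $m\mapsto m-|I_\sigma|\min(0,\langle e,m\rangle)\,\nu(e)$. This map fixes $\Lambda_\sigma$, preserves $M_\sigma$, and sends $\nu(p)$ to $\nu(p^\sharp)$. The characters $z^n$, $n\in K$, are unchanged, and $\cE_i$ is given by $z^e=c_i$. Part (ii) now follows from the toric case.
\end{proof}

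Consider a vertex $V$ of a disk, lying on $\sigma$. Let $\bb=\ba_V$, let $p_1,\dots,p_r$ be the vectors $p_E$ of the incoming edges, and let $p_0=\sum_{j\geq1}p_j+p(\bb)$. The contact orders at $V$ are $u_j=\nu(p_j)$ for $j\geq1$, and $u_0=-\nu(p_0)$.

Let $\sN_g$ be the moduli space of genus $g$ stable log maps to $S_\sigma$ with these contact orders, and with intersection numbers $\bb$ with the $\cE_i$. It has virtual dimension $g+r$. The $j$-th marked point maps to a boundary curve of $S_\sigma$, and we put
\[
N_g=\int_{[\sN_g]^\vir}(-1)^g\lambda_g\prod_{j=1}^r\ev_j^*[\pt].
\]
The \emph{multiplicity} of the vertex is
\begin{equation}\label{eq_mult}
\sV_\sigma(p_1,\dots,p_r;\bb)=\Big(2\sin\frac\hbar2\Big)^{1-r}\prod_{j=1}^r|u_j|\ \sum_{g\geq0}N_g\,(\varpi_\sigma\hbar)^{2g-1+r}.
\end{equation}

\begin{proposition}\label{prop_vertex}
Composition with $S_\sigma\to\tX_\sigma$ lifts to a finite morphism $\sN_{g_V}\to\sM_V$. It sends $[\sN_{g_V}]^\vir$ to $\eta_\sigma[\sM_V]^\red$.
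\end{proposition}

\begin{proof}
Let $\fN$ be the stack of basic prestable log maps to $\cS$ with the given genus and contact orders. The class $[\sN_{g_V}]^\vir$ is the virtual pull-back of $[\fN]$ \cite{AW}. Define $\fZ'_V$ like $\fZ_V$, using $\cZ'$ in place of $\cZ$. The role of $K$ is then played by $K'=\Hom(\Lambda_\sigma,\Z)$, which contains $K$ with index $\eta_\sigma$.

\emph{Step 1: the underlying stacks of $\fZ'_V$ and $\fN$ are isomorphic.} Let $\cM_\cS$ be the divisorial log structure of $\cS$. We have $\cM_{\cZ'}^\gp|_\cS=\cM_\cS^\gp\oplus K'$. Take an object of $\fZ'_V$ over $B$. Its restriction to $\cM_\cS$ has non-negative contact orders. So it is the pull-back of a basic log map to $\cS$, over a log structure $\cM_B^0$ on the scheme underlying $B$. By Lemma \ref{lem_torsor}, its restriction to $K'$ is a homomorphism to $\cM_B^\gp$.

At a geometric point of $B$, let $C^0$ be the cone of tropical maps to $M_{\sigma,\RR}$ attached to the log map. The cone attached to the punctured map is
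\begin{equation}\label{eq_cone}
\{(h,m)\in C^0\times\Lambda_{\sigma,\RR}\mid h(V')+m\in\sigma_{V'}\text{ for all vertices }V'\}.
\end{equation}
It surjects onto $C^0$, and its fiber over $0$ is $\sigma$. Basicness therefore says that $\cM_B^\gp=(\cM_B^0)^\gp\oplus K'$, and that $\cM_B$ consists of the sections which are non-negative on \eqref{eq_cone}. The sections with zero $K'$-component form the face $\cM_B^0$. All other sections map to zero in $\mathcal O_B$, since this holds on the dense locus of type $\tau_V$ in the reduced stack $\fZ'_V$. So the log map determines the object.

Conversely, start from a basic log map. The same rules define a fine saturated log structure $\cM_B$, because \eqref{eq_cone} is compatible with passing to faces of $C^0$. Extend the log map by the identity on $K'$. The inequalities in \eqref{eq_cone} say that $\cM_{\cZ'}$ maps to $\cM_C$ away from the marked points. At the marked points, its image generates the puncturing. The structure maps are compatible, as sections with non-zero $K'$-component map to zero on both sides. This gives the inverse construction.

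\emph{Step 2: $\fZ'_V\to\fZ_V$ is finite of degree $\eta_\sigma$.} By Lemma \ref{lem_torsor}, a lift from $\cZ$ to $\cZ'$ is given by an extension of $K\to\Gamma(B,\cM_B^\gp)$ to $K'$. On fine saturated log schemes, such extensions are represented by a finite Kummer \'etale cover of $\fZ_V$. The stack $\fZ'_V$ is the closed substack of this cover on which the sections with non-zero $K'$-component map to zero.

On the dense locus of type $\tau_V$, we have $\overline\cM_B^\gp=K'$. There the cover is strict and \'etale of degree $[K':K]=\eta_\sigma$, and the closed condition holds automatically.

\emph{Step 3.} By the definition of $S_\sigma$, lifting a map from $\cS$ to $S_\sigma$ is the same as lifting the induced map from $\cZ$ to $Z$. Stability is unaffected, since $S_\sigma\to\tX_\sigma$ is finite. Hence $\sN_{g_V}=\fN\times_{\fZ_V}\sM_V$. The obstruction theories agree, because $\mathcal F$ pulls back to the log tangent bundle of $S_\sigma$. The result follows, since virtual pull-back commutes with finite push-forward.
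\end{proof}

\subsection{Gluing}\label{sec_gluing}

\begin{theorem}\label{thm_product}
Let $h$ be a disk of class $\ba$. Summing over all choices of genera $(g_V)$, with corresponding wall types $\tau$, we have
\[
\sum_{(g_V)}k_\tau\varpi_\tau|\Aut\tau|\,N_\tau\,\hbar^{2g(\tau)-1}
=\frac{|p(\ba)|}{2\sin(\hbar/2)}\prod_V\sV_{\sigma_V}\big((p_E)_{E\to V};\ba_V\big).
\]
\end{theorem}

\begin{proof}
The node of an edge $E$ maps to $\tX_{\sigma_E}\simeq\PP^1$. Let $\Delta$ be the product of the diagonals of these curves.

\emph{Step 1: the nodes avoid the zero-dimensional strata.} Consider a point of $\sM_V$, with tropicalization $h'$. To a flag $(V',E)$ of its dual graph, attach the moment $\langle\nu^{-1}u(V',E),h'(V')\rangle$, as in \cite{Mik}. The two flags of an edge have opposite moments. By \eqref{eq_balance}, the moments at each vertex sum to zero. So the moments of the legs sum to zero.

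The leg of $E$ has moment zero exactly when it lies in $p_E^\perp$, that is, when its marked point maps to the open stratum of $\tX_{\sigma_E}$. If this holds for the incoming legs, it therefore holds for the outgoing leg. By induction from the leaves, all evaluations lie in the open strata on the preimage of $\Delta$ in $\prod\sM_V$. We restrict \eqref{eq_split} to the open substacks where this is the case.

\emph{Step 2: the degree of the splitting map.} On these open substacks, the evaluation map from $\prod\fM_V^\ev$ to $\prod_E\tX_{\sigma_E}^2$ is flat. Indeed, $\fM_V^\ev$ is a torus torsor over the product of an open part of $\fM_V$ with the open strata. So the preimage $\fM^\Delta$ of $\Delta$ is reduced, and $[\fM^\Delta]=\Delta^![\prod\fM_V^\ev]$.

The dimension formula of \S\ref{sec_reduced} shows that $\fM^\Delta$ and $\fM^\ev(\tau)$ both have pure dimension $3g-d+d\,|E(G)|$. The finite map $\delta^\ev$ factors through $\fM^\Delta$. Its degree is the number of logarithmic gluings at a general point, where the pieces have types exactly $\tau_V$. These gluings form a fine saturated fiber product of log points \cite[Theorem D]{ACGS}. By \cite[Theorems 1.1 and 1.2]{Gr}, their number is $\mu=|\coker\Psi|$ whenever this is finite, where
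\[
\Psi\colon\prod_V\Lambda_{\sigma_V}\times\Z^{E(G)}\longrightarrow\prod_{E\in E(G)}\Lambda_{\sigma_E}
\]
has component $m_V+\ell_Eu_E-m_{V'}$ at an edge $E$ from $V$ to $V'$. Hence
\begin{equation}\label{eq_glue}
\delta_*[\sM(\tau)]^\red=\mu\cdot\Delta^!\prod_V[\sM_V]^\red .
\end{equation}

To compute $\mu$, add to $\Psi$ a variable $\ell$ and the component $m_V+\ell u_{L_\out}\in\Lambda_{\sigma_{L_\out}}$ for the leg. The new map is block triangular. It has one diagonal block $\Lambda_{\sigma_V}\oplus\Z\to\Lambda_{\sigma_E}$ for each vertex $V$ and its outgoing edge or leg $E$. This block has index $w_{\sigma_V}|p_E|$. So $\mu$ is finite. Since $\ker\Psi$ is the lattice of integral deformations of the disk, we obtain
\begin{equation}\label{eq_index}
k_\tau\,\mu=\prod_Vw_{\sigma_V}\,|p_{0,V}|,
\end{equation}
where $p_{0,V}$ is the outgoing vector at $V$.

\emph{Step 3: integration.} If $V$ has $r_V$ incoming edges, then $[\sM_V]^\red$ has dimension $g_V+r_V$ by Proposition \ref{prop_vertex}. So $[\sM(\tau)]^\red$ has dimension $g$. Since $G$ is a tree, $\lambda_g=\prod\lambda_{g_V}$.

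Write each diagonal as $\pt\times1+1\times\pt$. In a non-zero term, each vertex $V$ receives exactly $r_V$ point classes. By induction from the leaves, these are at its incoming edges. So the integral of $(-1)^g\lambda_g$ over \eqref{eq_glue} is $\mu\prod_Vn_{V,g_V}$, where
\[
n_{V,g_V}=\int_{[\sM_V]^\red}(-1)^{g_V}\lambda_{g_V}\prod_{E\to V}\ev_E^*[\pt].
\]

Fix $V$, and use the notation of \eqref{eq_mult}. The map $S_\sigma\to\tX_\sigma$ has ramification index $w_\sigma|p_j|/|u_j|$ along the $j$-th boundary curve. Its degree on that curve is therefore $\varpi_\sigma|u_j|/|p_j|$. By Proposition \ref{prop_vertex},
\[
n_{V,g}=\frac{\varpi_\sigma^r}{\eta_\sigma}\prod_{j=1}^r\frac{|u_j|}{|p_j|}\cdot N_g ,
\]
and so
\[
w_\sigma|p_0|\sum_g\varpi_\sigma^{2g}\,n_{V,g}\,\hbar^{2g-1+r}
=\frac{|p_0|}{|p_1|\cdots|p_r|}\Big(2\sin\frac\hbar2\Big)^{r-1}\sV_\sigma(p_1,\dots,p_r;\bb).
\]
Take the product over $V$ and use \eqref{eq_index}. The divisibilities telescope to $|p(\ba)|$, and $\sum_V(r_V-1)=-1$.
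\end{proof}

\subsection{Multiplicities of vertices}
We use two known results on surfaces.

\begin{theorem}[Bousseau]\label{thm_bousseau}
\begin{itemize}
\item[(i)] \cite{Bou19,Bou20} For a projective toric surface and non-zero contact orders $u_0,\dots,u_r$ with sum zero,
\[
\prod_{j=1}^r|u_j|\sum_gN_g\,\hbar^{2g-1+r}=\sum_{\mathrm{curves}}\ \prod_{\mathrm{vertices}}2\sin\frac{|\det(u',u'')|\,\hbar}2 ,
\]
where the sum is over tropical curves as in the definition of $\sT$.
\item[(ii)] \cite[\S5]{Bou20}, after \cite{BP}. Let $C$ be a $(-1)$-curve meeting the boundary transversally at one point. The degree $\ell$ covers of $C$ with one contact point contribute
\[
\sum_gN_g\,\hbar^{2g-1}=\frac{(-1)^{\ell-1}}{\ell\cdot2\sin(\ell\hbar/2)} .
\]
\end{itemize}
\end{theorem}

If the $u_j$ in (i) are collinear, the curves lie in fibers of a character. Both sides then vanish for $r\geq2$. The case $r=1$ is the bivalent vertex of \cite{Bou19}, where both sides equal $1$. The choice of fan does not matter, by \cite{AW}.

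For a joint $\sigma$, define
\[
\hT_\sigma(p_1,\dots,p_r;\bb)=\sum_{k\geq0}\frac1{k!}\sum\sT(p_1,\dots,p_r,\ell_1e_{i_1},\dots,\ell_ke_{i_k})\,R_{\ell_1}\cdots R_{\ell_k}.
\]
The inner sum is over $i_1,\dots,i_k\in I_\sigma$ and $\ell_1,\dots,\ell_k\geq1$ with $\sum_a\ell_a\one_{i_a}=\bb$.

\begin{proposition}\label{prop_outer}
If $\sigma$ is outer, then $\sV_\sigma=\hT_\sigma$, with one exception. For $r=0$ and $\bb=-\ell\one_i$, where $i\in I_\sigma$ and $\ell\geq1$, we have $\sV_\sigma=R_\ell$.
\end{proposition}

\begin{proof}
If $I_\sigma=\emptyset$, this follows from Theorem \ref{thm_bousseau}(i) and \eqref{eq_period}. Otherwise $\varpi_\sigma=1$, and we use the degeneration of \cite{GPS} and \cite[\S5]{Bou20}, where the case $r=0$ is treated.

After blowing up corners, we may assume that the divisors of the toric surface $\overline S$ which contain the blown-up points are disjoint. Degenerate $\overline S$ to the normal cone of these divisors. Then blow up the strict transforms of the constant sections through the points. The general fiber is $S_\sigma$. The special fiber consists of $\overline S$ and of blown-up ruled surfaces. Its dual complex is a decomposition of $M_{\sigma,\RR}$ with vertices $0$ and $v_i$, $i\in I_\sigma$. We extend the point conditions by general constant sections.

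By the decomposition formula \cite{ACGS1}, the invariant is a sum over rigid tropical types. A type contributes only if its graph is a tree, since otherwise $\lambda_g$ vanishes. To meet the point conditions, its incoming legs must lie on rays of the fan of $\overline S$. The relations \eqref{eq_balance} hold here too, because a vertex which meets the $i$-th exceptional divisor lies on $\RR_{\geq1}v_i$. So every edge lies on a line through the origin.

Rigidity excludes contracted edges. Consider a ray from the origin which contains a vertex other than $0$. By balancing, its outermost vertex carries a leg or meets an exceptional divisor, so the ray belongs to the fan. A vertex on this ray can slide unless it lies at some $v_i$. So all vertices lie at $0$ or at the $v_i$.

As in Step 1 of the proof of Theorem \ref{thm_product}, the point conditions force the nodes of the type into the interiors of the double curves. There the gluing is that of the classical degeneration formula; see \cite{KLR}, \cite[\S5]{Bou20} and \cite{Gr}. One pulls back the product of the virtual classes of the vertices by the diagonal, multiplies by the weights of the edges, and divides by the order of the automorphism group. As before, each vertex receives the point classes of its incoming edges. In the normalization \eqref{eq_mult}, a type thus contributes the product of the multiplicities of its vertices, divided by the order of its automorphism group.

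A vertex at $0$ has multiplicity $\sT$. The curves at a vertex $v_i$ lie in one fiber of the ruling, and there are two cases.
\begin{itemize}
\item The class has non-zero intersection with an exceptional curve. Then the fiber is fixed, so a contributing vertex has no incoming edge. It covers one of the two $(-1)$-curves of the fiber, and has multiplicity $R_\ell$.
\item The class is a multiple of the fiber. A contributing vertex is then bivalent, with multiplicity $1$.
\end{itemize}
A cover of the exceptional curve carries the outgoing leg, and is the whole curve. This is the exception in the statement. Every other contributing type has a single vertex at $0$, with covers of the other $(-1)$-curves attached. These types sum to $\hT_\sigma$.
\end{proof}

At an inner joint, the equality $\sV_\sigma=\hT_\sigma$ fails. It is restored by attaching covers of exceptional curves.

\begin{proposition}\label{prop_inner}
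If $\sigma$ is inner and $r\geq1$, then $\hT_\sigma(p_1,\dots,p_r;\bb)$ is equal to
\[
\sum_{k\geq0}\frac1{k!}\sum_{\substack{i_a\in I_\sigma\\ \ell_a\geq1}}\sV_\sigma\Big(p_1,\dots,p_r,-\ell_1e,\dots,-\ell_ke\,;\ \bb+\sum_{a=1}^k\ell_a\one_{i_a}\Big)R_{\ell_1}\cdots R_{\ell_k}.
\]
\end{proposition}

\begin{proof}
On the curves in question, $z^e$ has degree $D_e=\frac12\sum_{j=0}^r|\omega(e,p_j)|$. By Lemma \ref{lem_surfaces}(ii), a term vanishes unless
\begin{equation}\label{eq_flux}
\bb+\sum_a\ell_a\one_{i_a}=D_e\sum_{i\in I_\sigma}\one_i .
\end{equation}
In that case, Theorem \ref{thm_bousseau}(i) and \eqref{eq_period} give $\sV_\sigma=\sT(p_1^\sharp,\dots,p_r^\sharp,-\ell_1e,\dots,-\ell_ke)$.

Both sides of the proposition are now counts of plane tropical curves with $r$ given legs and with extra legs parallel to $e$. Place the lines of the extra legs in a very narrow strip around $\RR e$, and keep the other lines general. As the strip shrinks, each curve becomes a tree built from the $r$ given legs, which bends where its edges cross $\RR e$. By generality, this tree has no other vertex on $\RR e$ and no edge contained in it.

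Consider a crossing by an edge with vector $p$, and let $m=|\omega(e,p)|$. An extra leg $\pm\ell e$ attached there creates a vertex of multiplicity $[\ell m]$. The total factor for attaching legs of index $i$ and total weight $k_i$ is therefore the coefficient of $y^{k_i}$ in
\[
\exp\sum_{\ell\geq1}R_\ell\,[\ell m]\,y^\ell=\prod_{j=1}^m\big(1+q^{j-\frac{m+1}2}y\big).
\]
This is the quantum binomial coefficient $\binom m{k_i}_q$.

In the count defining $\hT_\sigma$, the crossing changes $p$ to $p+\sum_ik_ie$. Pull back the other count by the piecewise linear homeomorphism $p\mapsto p^\sharp$ of $P_{\sigma,\RR}$. This map preserves $\omega$ on each side of $\RR e$, so it preserves the multiplicities of the vertices. After pulling back, a crossing with weights $k'_i$ changes $p$ to $p+\sum_i(m-k'_i)e$.

Setting $k_i=m-k_i'$ at every crossing matches the two sets of trees. The factors agree, since $\binom m{k}_q=\binom m{m-k}_q$. By balancing, the sum of $m$ over all crossings is $D_e$. So \eqref{eq_flux} corresponds to the condition that the $k_i$ sum to $b_i$.
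\end{proof}

\subsection{The higher dimensional tropical vertex in all genera}

\begin{theorem}\label{thm_vertex}
Let $(X,D)$ be a log Calabi--Yau compactification of the cluster variety of a symplectic seed. Let $\ba\in\Z^I$ satisfy $p(\ba)\neq0$, and let $\tS$ be sufficiently fine. For every general $x\in p(\ba)^\perp$,
\[
\frac{2\sin(\hbar/2)}{|p(\ba)|}\,\GW_\ba^x=F_\ba^x ,
\]
unless $x\in\fod_i$ and $\ba\in\Z\one_i$ for some $i$. In that case the left side is $0$ for $\ba=\ell\one_i$ and $R_\ell$ for $\ba=-\ell\one_i$, where $\ell\geq1$. In particular, $\GW_\ba^x$ does not depend on $\tS$.
\end{theorem}

\begin{proof}
We may assume that the $e_i^\perp$ are unions of cones. By Proposition \ref{prop_types} and Theorem \ref{thm_product}, the left side is
\begin{equation}\label{eq_disks}
\sum_{\text{disks }h}\frac1{|\Aut h|}\prod_V\sV_{\sigma_V},
\end{equation}
and this sum has finitely many non-zero terms. Call a disk \emph{pruned} if each of its vertices without incoming edges lies on an outer joint and has class in $\NN^I$. We compare both \eqref{eq_disks} and $F_\ba^x$ with
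\begin{equation}\label{eq_pruned}
\sum_{\text{pruned disks }h}\frac1{|\Aut h|}\prod_V\hT_{\sigma_V}.
\end{equation}

Take a disk which contributes to \eqref{eq_disks}. By Lemma \ref{lem_surfaces}(ii), its vertices without incoming edges are outer. By Proposition \ref{prop_outer}, their classes lie in $\NN^I$ or are of the form $-\ell\one_i$.

From a vertex of class $-\ell\one_i$, follow the outgoing edge through all bivalent vertices of class zero. This chain has multiplicity $R_\ell$. It runs in the direction $v_i$, so it stays in the interior of a cone $\rho\subset\fod_i$ of $\Sigma$. Either it ends at $x$ and is the whole disk, or it is attached to a vertex on an inner joint. In the second case, that vertex has an incoming edge not parallel to $v_i$, since otherwise its multiplicity would vanish.

Remove all the attached chains, and add their classes to the vertices where they were attached. The result is a pruned disk. Conversely, at a vertex of a pruned disk on an inner joint $\sigma$, there is exactly one such chain to attach for each $i\in I_\sigma$ and $\ell\geq1$. It starts on the facet of $\rho$ opposite to $v_i$. By Proposition \ref{prop_inner}, summing over the attached chains gives $\hT_\sigma$. So \eqref{eq_disks} equals \eqref{eq_pruned}, plus $R_\ell$ if $\ba=-\ell\one_i$ and $x\in\fod_i$.

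Now take a flow tree which contributes to $F_\ba^x$. Follow an unbounded leg of class $\ell\one_i$ through all bivalent vertices. This chain runs in the direction $-v_i$, and it begins in the interior of a cone $\rho\subset\fod_i$ of $\Sigma$. Consider its part in the interior of $\rho$. If this part ends at $x$, it is the whole flow tree. Otherwise it ends at a vertex $V$ with $i\in I_{\sigma_V}$, and we remove it and add $\ell\one_i$ to $\ba_V$.

Doing this for all unbounded legs gives a pruned disk, since $\sT$ vanishes on two or more collinear vectors. Conversely, the flow trees which give a fixed pruned disk are obtained by decomposing each $\ba_V$ into classes $\ell\one_i$, $i\in I_{\sigma_V}$, and attaching half-lines. By the definition of $\hT$, it follows that $F_\ba^x$ equals \eqref{eq_pruned}, plus $R_\ell$ if $\ba=\ell\one_i$ and $x\in\fod_i$.

Finally, $F^x_{\ell\one_i}=R_\ell$ and $F^x_{-\ell\one_i}=0$, which gives the exceptional values.
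\end{proof}

\section{Refined DT/higher genus punctured GW correspondence}

\subsection{The correspondence}

\begin{theorem}\label{thm_main}
Let $(\psi,\delta_i,t_i)$ be compatibility data between $(Q,W,\gamma)$ and a symplectic seed, and let $(X,D)$ be a log Calabi--Yau compactification of the cluster variety. Let $x\in\psi(\gamma)^\perp$ be general, with $x\notin\fod_i$ whenever $\gamma$ is a multiple of $\delta_i$. Then
\[
\bO_\gamma^{+,\psi^\vee(x)}(q)=\frac{2\sin(\hbar/2)}{|\psi(\gamma)|}\sum_{\substack{\ba\in\NN^I\\ \sum a_i\delta_i=\gamma}}t^\ba\,\GW_\ba^x .
\]
\end{theorem}

\begin{proof}
Each $\ba$ in the sum has $p(\ba)=\psi(\gamma)$, and it is not an exceptional class of Theorem \ref{thm_vertex}. Substitute that theorem into Proposition \ref{prop_flow}.
\end{proof}

Theorem \ref{thm_A} is the case $\delta_i=s_i$, $t_i=1$.

\begin{remark}\label{rem_genus0}
By Remark \ref{rem_vir}, the limit $\hbar\to0$ of Theorem \ref{thm_A} reads
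\[
\bO_\gamma^{+,\theta}(1)=\frac1{|\psi(\gamma)|}\sum_{g(\tau)=0}k_\tau N_\tau .
\]
This only requires \eqref{eq_compatible} at $q^{1/2}=1$, as Proposition \ref{prop_flow} specializes there. The sum may be computed on $X$ instead of $\tX$, by the invariance of the canonical wall structure under log modifications \cite{J}.

In the arXiv version of \cite{AB}, the denominator is written $|\gamma|$. It should be read as $|\psi(\gamma)|$ when the two differ. For example, take the $2$-Kronecker quiver, $N=\Z^2$, $\omega=\det$, $e_1=(1,1)$, $e_2=(-1,1)$ and $\gamma=s_1+s_2$. The moduli space is $\PP^1$, while $k_\tau=N_\tau=|\psi(\gamma)|=2$.
\end{remark}

\subsection{Arbitrary quivers with potential}

\begin{lemma}\label{lem_weights}
Let $\delta\in N_Q^+$ be primitive, and let $n\geq1$. There is a finite family $(t_j)$, each member a root of unity times a rational power of $q$, such that $\bO_{\ell\delta}^{+,\star}=R_\ell\sum_jt_j^\ell$ for $1\leq\ell\leq n$.
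\end{lemma}

\begin{proof}
Put $\kappa_m=\kappa(m\delta)$ and $A_m=[m]\,\Omega_{m\delta}^{+,\star}\in\Z[q^{\pm1/2}]$. By \eqref{eq_rational},
\[
\bO_{\ell\delta}^{+,\star}/R_\ell=(-1)^{\ell-1}\sum_{km=\ell}m\,\kappa_m^{k-1}A_m(q^k).
\]
For every $\ell$, a monomial $q^{j/2}$ of $A_m$ contributes $-\kappa_m\sum t^\ell$ to the right side, where $t$ runs over the solutions of $(-t)^m=\kappa_mq^{j/2}$. So for $\ell\leq n$ the right side is a finite integral combination of functions $\ell\mapsto t^\ell$. Negative coefficients are removed by the identity $-t^\ell=\sum_\zeta(\zeta t)^\ell$, valid for $1\leq\ell\leq n$, where $\zeta$ runs over the non-trivial $(n+1)$-st roots of unity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Apply Lemma \ref{lem_weights} to each primitive $\delta\leq\gamma_0$. This gives a finite family $(\delta_i,t_i)_{i\in I}$, with $\delta_i$ primitive, such that \eqref{eq_compatible} holds for all $0<\delta\leq\gamma_0$. If $Q$ is acyclic, take instead the family $(s_i,1)_{i\in Q_0}$, for which \eqref{eq_compatible} holds for all $\delta$. Put
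\[
N=N_Q\oplus M_Q,\qquad\omega\big((n,m),(n',m')\big)=\omega_Q(n,n')+m'(n)-m(n'),
\]
and let $\psi(n)=(n,0)$ and $e_i=\psi(\delta_i)$. The form $\omega$ is unimodular, so the vectors $v_i=(\omega_Q(\delta_i,-),\delta_i)\in M_Q\oplus N_Q$ are primitive. We obtain a symplectic seed, and compatibility data for every $\gamma\leq\gamma_0$. Moreover, $|\psi(\gamma)|=|\gamma|$ and $\psi^\vee(\theta,\xi)=\theta$.

Choose $\Sigma$ so that the hyperplane $\sum_{j\in Q_0}\xi_j=0$ is a union of cones. The $v_i$ lie strictly on its positive side, so every $\fod_i$ lies in the half-space $\sum\xi_j\geq0$. If $\theta$ is $\gamma$-general and $\xi\in\RR_{<0}^{Q_0}$ avoids countably many hyperplanes, then $x=(\theta,\xi)$ is general in $\psi(\gamma)^\perp$ and lies on no $\fod_i$. Theorem \ref{thm_main} now applies.
\end{proof}

\section{Examples}

\subsection{Acyclic quivers}
For an acyclic quiver, $\Omega_\gamma^{+,\theta}(q)$ is the symmetrized Poincar\'e polynomial of the intersection cohomology of the moduli space, provided that stable representations exist \cite{MR}. By Theorem \ref{thm_B}, one cluster variety computes these Betti numbers for all $\gamma$ and all general $\theta$.

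For example, let $Q$ be the chain $1\to2\to3\to4$, with $a$, $b$ and $c$ arrows. The form $\omega_Q$ has rank four. Take $\gamma=(1,1,1,1)$, and $\theta$ positive on $s_1$, $s_1+s_2$ and $s_1+s_2+s_3$. The moduli space is $\PP^{a-1}\times\PP^{b-1}\times\PP^{c-1}$, and so
\[
\GW_\gamma^x=\frac{[a]\,[b]\,[c]}{2\sin(\hbar/2)} .
\]

To see multiple covers, take the $m$-Kronecker quiver, with $\gamma=2s_1+s_2$ and $\theta(s_2)<0$. The cluster variety has dimension four. Two flow trees contribute. Both branch on a joint with $w_\sigma=m$, $\eta_\sigma=m^2$ and $\varpi_\sigma=m$. We find
\[
2\sin\frac\hbar2\cdot\GW_\gamma^x=\frac12\sT(e_1,e_1,e_2)+R_2\,\sT(2e_1,e_2)=\frac{[m]^2}2-\frac{[2m]}{2[2]}=\frac{[m][m-1]}{[2]} .
\]
This is the symmetrized Poincar\'e polynomial of the moduli space $\mathrm{Gr}(2,m)$.

\subsection{Cancellation of exceptional curves}
Let an edge with vector $p$ cross $\fod_i$ at an inner joint, where $I_\sigma=\{i\}$ and $|\omega(e_i,p)|=1$. The corresponding component meets $\cE_i$ once. Attach covers of exceptional curves of total degree two. The resulting configuration has intersection number $-1$ with $\cE_i$, and no flow tree corresponds to it.

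There are two such configurations, with two simple covers or with one double cover. Their multiplicities are
\[
\tfrac12\,\sT(p^\sharp,-e_i,-e_i)=\tfrac12\qquad\text{and}\qquad R_2\,\sT(p^\sharp,-2e_i)=-\tfrac12 .
\]
Both are non-zero, and they cancel. So Theorem \ref{thm_vertex} holds only after summing over wall types. The individual terms are given by Theorem \ref{thm_product}.

\end{document}
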